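# Infinite loop spaces and spectral Mackey functors for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact Lie group $G$ we prove a recognition principle for genuine equivariant infinite loop spaces, and we describe genuine $G$-spectra as spectral Mackey functors on a geometric category of correspondences. The finite sets of the classical theory are replaced by manifolds with a vector field. We prove the same for Schwede's global spectra. We also settle a question of Brink and Lenz by showing that every module over global spaces that is stable in the sense of Gepner and Nikolaus is zero.

## 1. Introduction

### 1.1. The problem and previous results

What structure on a $G$-space makes it the zeroth space of a genuine $G$-spectrum?

For finite $G$, the answer is a grouplike system of coherent sums indexed by finite $H$-sets, for $H\le G$ [Sh, CW, MMO]. The stable form of this answer is the theorem of Guillou and May that $G$-spectra are spectral Mackey functors on spans of finite $G$-sets [GuM, Ba]. Lenz [Le] proved the global version for finite groups.

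For groups of positive dimension these problems have remained open, because finite sets do not see transfers along subgroups of infinite index. The operadic and Segal machines deloop only with respect to representations whose isotropy groups have finite index [MMO]. Both approaches fail for the complete universe already when $G$ is the circle [Bl]. The best positive results that I know are the following.

- Lewis, May and McClure [LMM] determined which *ordinary* cohomology theories extend to $RO(G)$-graded ones.
- Caruso and Waner [CaW] modelled the fixed points of *free* infinite loop $G$-spaces by configurations of orbits.
- Blumberg [Bl] characterized the continuous functors on all finite $G$-CW complexes that yield genuine $\Omega$-spectra, by excision and an Atiyah duality condition.
- Schwede and Shipley [SS] described $G$-spectra as presheaves on the stable orbit category, which is itself defined using $G$-spectra.
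- Gepner–Meier [GM], Cnossen [Cn], Linskens–Nardin–Pol [LNP] and Brink–Lenz [BL] gave universal properties of the *categories* of equivariant and global spectra.

None of these describes the structure on a general zeroth space. We do so for all compact Lie groups.

### 1.2. Correspondences

A *$G$-manifold* is a smooth $G$-manifold without boundary that embeds equivariantly in a finite-dimensional representation. This is a finiteness condition, which closed $G$-manifolds satisfy by the Mostow–Palais theorem. Components may have different dimensions. Maps, open subsets, functions, metrics, connections and vector fields are always equivariant or invariant. We write $\mathrm{Mfd}_G$ for the category of $G$-manifolds.

**Definition 1.1.** A *correspondence* from $X$ to $Y$ is a diagram of $G$-manifolds
$$X\xleftarrow{\ p\ }Z\xrightarrow{\ f\ }Y$$
in which $p$ is a submersion, together with

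- a vector field $v$ on $Z$, tangent to the fibres of $p$, whose zero set $S$ is proper over $X$;
- a connection, that is, a linear right inverse $h\colon p^*TX\to TZ$ of $dp$.

We combine these into the affine right inverse $\lambda(\xi)=h(\xi)+v$. The composite with a correspondence $(Z',p',f',\lambda')$ out of $Y$ is $Z\times_YZ'$, with
$$\lambda''(\xi)=\big(\lambda\xi,\ \lambda'(df(\lambda\xi))\big).\tag{1}$$

A *2-cell* is an embedding $i\colon Z_1\to Z_2$ over $X\times Y$ with $di\circ\lambda_1=\lambda_2$ and $i(S_1)=S_2$ that is *repelling*. This means that, at every zero, the linearization of $v_2$ acts on the normal space of $Z_1$ with eigenvalues of positive real part.

This defines a 2-category $\mathbf{Corr}_G$ (§2.1). Taking classifying spaces of its morphism categories gives an ∞-category $\mathrm{Corr}_G$. Taking $p=\mathrm{id}$ gives a functor $\gamma\colon\mathrm{Mfd}_G\to\mathrm{Corr}_G$.

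A correspondence represents the operation "pull back along $f$, then sum over the zeros of $v$". The connection is a contractible choice, needed only for composition. For example:

- A finite covering, with $v=0$, gives a classical transfer.
- The orbit $G/H$ over a point, with $v=0$, gives the transfer from $H$ to $G$.
- Each element of the Lie algebra of $N_GH/H$ gives a vector field on $G/H$, which has no zeros unless the element is $0$. Dimension-shifting transfers enter through such families.
- The line with vector field $-x\,\partial_x$ gives $-1$.

**Definition 1.2.** Let $\mathcal D$ be a presentable ∞-category. A *Mackey functor* is a functor $F\colon\mathrm{Corr}_G^{\mathrm{op}}\to\mathcal D$ whose restriction to $\mathrm{Mfd}_G$ is a homotopy invariant sheaf. That is, it satisfies descent for invariant open covers, and $F(X)\to F(X\times\mathbb R)$ is an equivalence. We write $\mathrm{Mack}_G(\mathcal D)$ for the ∞-category of Mackey functors.

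### 1.3. Results

Let $\mathcal S$, $\mathcal S_G$ and $\mathrm{Sp}_G$ denote spaces, $G$-spaces and genuine $G$-spectra. Let $\mathrm{Sp}_G^{\ge0}$ consist of the spectra with $\pi_k^H=0$ for all $k<0$ and all closed $H\le G$. Put $\mathbb A^n=\{t\in\mathbb R^{n+1}:\sum t_i=1\}$.

**Theorem A (Recognition principle).** *Let $G$ be a compact Lie group.*

1. *There are equivalences*
$$\mathrm{Sp}_G^{\ge0}\simeq\mathrm{Mack}_G(\mathcal S),\qquad \mathrm{Sp}_G\simeq\mathrm{Mack}_G(\mathrm{Sp}).$$
*The Mackey functor of $E$ sends $X$ to the space, respectively spectrum, of maps $\Sigma^\infty_+X\to E$. The smash product corresponds to the localized Day convolution for the product of manifolds.*
2. *For a $G$-space $A$, the space of connective genuine $G$-spectra $E$ equipped with an equivalence $\Omega^\infty E\simeq A$ is the space of extensions of $X\mapsto\mathrm{Map}_G(X,A)$ along $\gamma$.*
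3. *Every functor $F\colon\mathrm{Corr}_G^{\mathrm{op}}\to\mathcal S$ taking finite disjoint unions to products naturally determines a connective genuine $G$-spectrum $\mathbb KF$ with*
$$(\Omega^\infty\mathbb KF)^H\simeq|F(\mathbb A^\bullet\times G/H)|.$$

Smooth families of correspondences form the *geometric Burnside ∞-category* $\mathcal B_G$, with mapping spaces
$$\mathcal B_G(X,Y)=|\mathrm{Corr}_G(\mathbb A^\bullet\times X,Y)|.$$
Let $\mathcal B_G^{\mathrm{orb}}$ be its full subcategory on the finite disjoint unions of orbits.

**Theorem B (Barratt–Priddy–Quillen and Guillou–May theorems).** *There is a functor $\Phi\colon\mathcal B_G\to\mathrm{Sp}_G$ extending $\Sigma^\infty_+$ such that, for closed $X$ and arbitrary $Y$,*
$$\mathcal B_G(X,Y)\xrightarrow{\ \simeq\ }\mathrm{Map}_{\mathrm{Sp}_G}(\Sigma^\infty_+X,\Sigma^\infty_+Y).$$
*It induces equivalences with the categories of product-preserving functors*
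$$\mathrm{Sp}_G^{\ge0}\simeq\mathrm{Fun}^\times\big((\mathcal B_G^{\mathrm{orb}})^{\mathrm{op}},\mathcal S\big),\qquad\mathrm{Sp}_G\simeq\mathrm{Fun}^\times\big((\mathcal B_G^{\mathrm{orb}})^{\mathrm{op}},\mathrm{Sp}\big).$$

Let $\mathrm{Lie}$ be the *ordinary* category of compact Lie groups and continuous homomorphisms. Let $\mathrm{Corr}_{\mathrm{gl}}\to\mathrm{Lie}$ be the cartesian fibration classified by $G\mapsto\mathrm{Corr}_G$. A morphism $(G,X)\to(K,Y)$ is thus a homomorphism $\alpha\colon G\to K$ together with a correspondence from $X$ to $\alpha^*Y$.

A *global Mackey functor* is a functor $F$ on $\mathrm{Corr}_{\mathrm{gl}}^{\mathrm{op}}$ such that each $F(G,-)$ is a Mackey functor and $F(G,G/H)\to F(H,*)$ is an equivalence for all closed $H\le G$.

**Theorem C (Global recognition principle).** *Global Mackey functors in spectra are equivalent to Schwede's global spectra [Sch], for the family of all compact Lie groups. Global Mackey functors in spaces are equivalent to connective global spectra.*

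Gepner and Nikolaus announced a different description of global spectra, as the free stable module over global spaces in a sense recalled in §7. Brink and Lenz report a gap in that argument and leave the statement open [BL, final remark of Part II].

**Theorem D.** *Every presentable module over global spaces that is stable in the sense of Gepner and Nikolaus is zero. In particular, the announced description is false.*

Theorem A involves no group completion, since $-1$ is a correspondence. Some subtraction is unavoidable for general $G$. For example, the transfer of $1$ from $O(2)$ to $SO(3)$ restricts to the Klein four-group $D$ as the equivariant Euler characteristic of $\mathbb{RP}^2$, which is
$$3[D/D]-\textstyle\sum_{|C|=2}[D/C]+[D/e].$$

### 1.4. Sources of the ideas

The shape of Theorem A follows the motivic recognition principle [EHKSY]. The linear correspondences of §3 are analogues of Voevodsky's framed correspondences [GP]. For the trivial group, Bachmann and Hoyois [BH, Appendix C] give a sheaf-theoretic description using finite coverings. Blakey and Keenan [BK] describe modules over nonequivariant Thom spectra as sheaves with Gysin maps.

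Individual transfers attached to fixed point problems and vector fields are due to Dold [Do] and Becker–Gottlieb [BG]. Our 2-cells are modelled on embeddings of Kuranishi charts. As in derived bordism [Pa], zero sets are never perturbed, so the failure of equivariant transversality does no harm. The method of §3 is that of Madsen and Weiss [MW].

## 2. Preliminaries

### 2.1. The 2-category

By (1), the vector field of a composite is $v''=(v,\ h'(df\,v)+v')$. Its zero set is $S\times_YS'$, which is proper over $X$.

A vertical composite of 2-cells is repelling, because its normal linearization is an extension of the two given ones. For horizontal composition, formula (1) shows that $i\times i'$ preserves $\lambda''$. The projection $Z\times_YZ'\to Z$ carries $v''$ to $v$, and on its fibre over a zero of $v$ we have $v''=v'$. So the normal linearization of $i\times i'$ is again an extension of those of $i$ and $i'$.

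To make composition strictly associative and unital, we present the underlying *set* of $Z$ as a subset of $X\times\mathbb R^n$, with $p$ the projection and $n$ part of the data. The 2-cells ignore this presentation. The composite is presented as
$$\{(x,a,b):(x,a)\in Z,\ (f(x,a),b)\in Z'\}.$$

For a manifold $T$ with trivial action, let $\mathbf{Corr}_G[T]$ have morphism categories $\mathbf{Corr}_G(T\times X,Y)$. To compose, regard a correspondence from $T\times X$ to $Y$ as one to $T\times Y$. These 2-categories are strictly contravariant in $T$ and in $G\in\mathrm{Lie}$. We define $\mathcal B_G$ by taking nerves of the morphism categories of $\mathbf{Corr}_G[\mathbb A^\bullet]$ and passing to diagonals.

A correspondence out of a disjoint union is a correspondence out of each summand. Hence finite disjoint unions are coproducts in $\mathrm{Corr}_G$.

### 2.2. Concordance

For a presheaf of spaces $P$ on manifolds without action, put $\|P\|=|P(\mathbb A^\bullet)|$. For presheaves of categories, first take classifying spaces. A *concordance equivalence* is a map inverted by $\|{-}\|$.

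The functor $\|{-}\|$ preserves colimits and finite products, and $\|\mathbb R\|\simeq *$. It therefore takes homotopies $\mathbb R\times P\to Q$ to homotopies.

**Lemma 2.1.** *A map $u\colon P\to Q$ is a concordance equivalence in each of the following cases.*

(a) *For every manifold $T$ and every map $T\to Q$, the map $P\times_QT\to T$ is a concordance equivalence.*

(b) *Both $P$ and $Q$ are sheaves of sets, and the following holds. Given $q\in Q(M)$ and a lift of $q$ near a closed set $A\subset M$, the germ of that lift extends to an element of $P(M)$ whose image is concordant to $q$ relative to a neighbourhood of $A$.*

(c) *Both $P$ and $Q$ are presheaves of categories, and $d/u\to T$ is a concordance equivalence for every object $d\in Q(T)$. Here $d/u$ is the presheaf of comma categories $M\mapsto\coprod_{g\colon M\to T}(g^*d/u_M)$.*

*Proof.* For (a), write $Q$ as a colimit of representables and use universality of colimits. Part (b) is [MW, Proposition 2.18].

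For (c) we follow Quillen's proof of his Theorem A. Consider the bisimplicial presheaf of diagrams
$$(d_k\to\dots\to d_0\to ua_0,\ \ a_0\to\dots\to a_l).$$
Its projection to the nerve of $P$ is an objectwise equivalence. Its projection to the nerve of $Q^{\mathrm{op}}$ is a concordance equivalence for each $k$, by (a). Comparing with the same construction for $\mathrm{id}_Q$ gives the claim. ∎

### 2.3. Homotopy invariant sheaves

The next lemma is a form of the known description of $G$-spaces by sheaves; see [Cn2].

**Lemma 2.2.** *The functor $A\mapsto\mathrm{Map}_G(-,A)$ from $\mathcal S_G$ to presheaves on $\mathrm{Mfd}_G$ is fully faithful and lands in homotopy invariant sheaves. A map of homotopy invariant sheaves of spaces is an equivalence if it is one on orbits.*

*Proof.* Descent holds because each fixed set $X^H$ is the homotopy colimit of any covering sieve of open subsets [HA, A.3.1]. Homotopy invariance is clear.

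The left adjoint sends $P$ to the $G$-space with $H$-fixed points $\|P(-\times G/H)\|$. Indeed, both descriptions preserve colimits, and they agree on representables because the smooth singular complex of $X^H$ models $X^H$. The counit is therefore an equivalence.

For the last claim, restrict the sheaves to the open subsets of $X/G$. Invariant polynomials embed this space in a Euclidean space, so its open subsets are paracompact of bounded covering dimension. Equivalences of sheaves are then detected on stalks [HTT, 7.2.3.6 and 7.2.1.17]. An orbit has a neighbourhood basis of tubes $G\times_HW$. By homotopy invariance, the stalk there is the value on $G/H$. ∎

## 3. Linearizing correspondences

Let $\mathbf L$ be the ordinary category of orthogonal representations $(\mathbb R^n,\rho)$ of $G$ and equivariant isometric embeddings. Direct sum is strictly associative on $\mathbf L$.

A *linear correspondence* from $X$ to $Y$ is a pair $(V,\phi)$, where $V\in\mathbf L$ and
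$$\phi\colon X_+\wedge S^V\to Y_+\wedge S^V$$
is a continuous based $G$-map that is smooth on $U_\phi=\phi^{-1}(Y\times V)\subset X\times V$. Write $\phi|_{U_\phi}=(f_\phi,v_\phi)$.

A 2-cell $(V,\phi)\to(V',\phi')$ is an isometric embedding $V\to V'$ that identifies $\phi'$ with the suspension of $\phi$ by the orthogonal complement. The composite of $(V,\phi)$ and $(W,\psi)$ has representation $V\oplus W$ and is given by
$$(x,a,b)\mapsto\big(f_\psi(y,b),\ v_\phi(x,a),\ v_\psi(y,b)\big),\qquad y=f_\phi(x,a).\tag{2}$$
As in §2.1 we obtain 2-categories $\mathbf{Lin}_G[T]$ and an ∞-category $\mathcal B_G^{\mathrm{lin}}$.

Send $(V,\phi)$ to $X\leftarrow U_\phi\to Y$, with vector field $v_\phi$ and the product connection. Formulas (1) and (2) agree, and a linear 2-cell has the identity as its normal linearization. We therefore have strict 2-functors $\mathbf{Lin}_G[T]\to\mathbf{Corr}_G[T]$, natural in $T$ and $G$.

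**Theorem 3.1.** *The functor $\mathcal B_G^{\mathrm{lin}}\to\mathcal B_G$ is an equivalence.*

*Proof.* Fix $X$ and $Y$, and consider the presheaves of categories
$$\mathcal L(T)=\mathbf{Lin}_G(T\times X,Y),\qquad\mathcal C(T)=\mathbf{Corr}_G(T\times X,Y).$$
Define $\mathcal G^\nabla$ like $\mathcal C$, but retain connections and 2-cells only as germs along the zero set. Define $\mathcal G$ like $\mathcal G^\nabla$, but omit connections altogether. We have maps
$$\mathcal L\to\mathcal C\to\mathcal G^\nabla\to\mathcal G.$$
We show that the second map, the third map and the total composite are concordance equivalences. Then so is the first, which is the claim.

**Step 1: passing to germs.** Let $d\in\mathcal G^\nabla(T)$, and choose a representative of its connection. Small open neighbourhoods of the zero set of $d$ define objects of the comma category of $\mathcal C(T)\to\mathcal G^\nabla(T)$ under $d$.

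Any two objects of this comma category receive maps from one sufficiently small neighbourhood. Any two parallel arrows are equalized by a smaller one. So the comma category is cofiltered, and Quillen's Theorem A shows that $\mathcal C\to\mathcal G^\nabla$ is an objectwise equivalence on classifying spaces.

**Step 2: forgetting connections.** We apply Lemma 2.1(a) in each degree of the nerves. Take a chain of $q$ morphisms in $\mathcal G(T)$. After shrinking around the zero set, it is a flag of closed submanifolds $Z_0\subset\dots\subset Z_q$, each submersive over $B=T\times X$.

Locally this flag is $B\times\mathbb R^{n_0}\subset\dots\subset B\times\mathbb R^{n_q}$, so locally there is a connection on $Z_q$ tangent to every $Z_k$. This condition is affine. A partition of unity and averaging over $G$ therefore give a global invariant connection $h_0$ with the same property.

The fibre over our chain consists of maps $g\colon M\to T$ together with compatible germs of connections $h$ on the pulled back chain. The formula $(1-t)h+t\,g^*h_0$ deforms this fibre onto $T$. Thus $\mathcal G^\nabla\to\mathcal G$ is a concordance equivalence.

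**Step 3: the comma categories of $u\colon\mathcal L\to\mathcal G$.** Fix $d=(Z,p,f,v)\in\mathcal G(T)$. For $V\in\mathbf L$ define two presheaves of sets.

- An element of $E_V(M)$ is a map $M\to T$ together with a germ, along the zero set $S_M$, of an embedding $i\colon Z_M\to M\times X\times V$ over $M\times X$. The subscript $M$ denotes pullback.
- An element of $K_V(M)$ is an element of $E_V(M)$ together with $(V,\phi)\in\mathcal L(M)$ such that $i$ is a morphism $d_M\to u(V,\phi)$. We call such a $\phi$ *admissible* for $i$.

The presheaf $d/u$ is the Grothendieck construction $\int_{V\in\mathbf L}K_V$, whose classifying space is the homotopy colimit of the $K_V$. By Lemma 2.1(c), it suffices to show that $\int_VE_V\to T$ and all the maps $K_V\to E_V$ are concordance equivalences.

**Step 4: the choice of embedding.** Choose an equivariant embedding $e\colon Z\to V_0$ in a representation. It gives a section of $\int_VE_V\to T$. Denoting embeddings by their linear components, consider
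$$(V,i)\longmapsto\big(V\oplus V_0,\ ((1-t)i,\ te)\big),\qquad t\in C^\infty(M).$$
Locally on $M$, one of $t$ and $1-t$ is nowhere zero, so this is again a germ of an embedding. The formula is natural in $V$ and $M$, and thus defines a homotopy of endofunctors.

At $t=0$ it receives a natural transformation from the identity. At $t=1$ it receives one from the endofunctor given by the section. Hence $\int_VE_V\to T$ is a concordance equivalence.

**Step 5: the choice of admissible map.** For a fixed germ $i$, admissibility is local on $M$. The fibres of $K_V\to E_V$ are therefore sheaves of sets. By Lemma 2.1(a) and (b), it suffices to prove the following.

> Let $i\in E_V(M)$, let $A\subset M$ be closed, and let $\phi_1$ be admissible over an open set $O\supset A$. Then there is an admissible $\phi$ over $M$ that agrees with $\phi_1$ near $A$.

Put $B=M\times X$ and drop the subscript $M$. Shrink $Z$ around $S$ and identify it with a submanifold of $B\times V$. Since $S$ is proper over $B$, it is closed in $B\times S^V$. Admissibility of $\phi$ now means three things:

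- the zero set of $v_\phi$ is $S$;
- $(f_\phi,v_\phi)=(f,v)$ on $Z$ near $S$;
- the normal linearization of $v_\phi$ is repelling.

*Extension near $S$.* Choose a fibrewise tubular neighbourhood $U$ of $Z$. Its points are uniquely of the form $z+n$, with $n$ a short vector orthogonal to the fibre of $Z$ at $z$. Put
$$f_0(z+n)=f(z),\qquad v_0(z+n)=v(z)+n.$$

Write $(f_1,v_1)$ for the components of $\phi_1$. Choose $\beta\colon M\to[0,1]$ supported in $O$ and equal to $1$ on an open set $O_1\supset A$. Fix a Riemannian metric on $Y$. After shrinking $U$ around $S$, we may assume the following over $\operatorname{supp}\beta$: the set $U$ lies in $U_{\phi_1}$, the pair $(f_1,v_1)$ equals $(f,v)$ on $Z\cap U$, and $f_1$ is within the injectivity radius of $f_0$. Define on $U$
$$v_2=(1-\beta)v_0+\beta v_1,\qquad f_2=\exp_{f_0}\!\big(\beta\exp_{f_0}^{-1}f_1\big).$$

These maps restrict to $v$ and $f$ on $Z\cap U$. If $N$ is the normal linearization of $v_1$, then that of $v_2$ is $(1-\beta)\,\mathrm{id}+\beta N$. It is repelling, and in particular invertible. By the inverse function theorem, the zeros of $v_2$ near $S$ lie on $Z$. So after shrinking $U$ again, the zero set of $v_2$ is exactly $S$.

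Over $O_1$ we have $(f_2,v_2)=(f_1,v_1)$. The two pairs therefore glue to a pair $(f_3,v_3)$ on $U^+=U\cup(U_{\phi_1}|_{O_1})$, with zero set $S$.

*Cutting off.* Choose $\chi_1\colon M\to[0,1]$ supported in $O_1$ and equal to $1$ near $A$. Choose $\chi_2\colon B\times S^V\to[0,1]$ supported in $U$ and equal to $1$ near $S$. Put $\chi=1-(1-\chi_1)(1-\chi_2)$. Define
$$\phi=(f_3,\ v_3/\chi)\quad\text{on }U^+\cap\{\chi>0\},$$
and let $\phi$ be the base point elsewhere.

We check continuity at a point $w\in B\times S^V$ that is sent to the base point.

- If $w\in U^+$, then $\chi(w)=0$ and $v_3(w)\ne0$. So $v_3/\chi$ tends to infinity at $w$, while $f_3$ is continuous there.
- If $w\notin U^+$ lies over $O_1$, then $\phi_1(w)$ is the base point. Near $w$, the map $\phi$ is obtained from $\phi_1$ by scaling the $V$-component by factors in $[1,\infty]$. The base point has a neighbourhood basis stable under such scalings, so $\phi$ is continuous at $w$.
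- Otherwise $w$ lies outside the supports of $\chi_1$ and $\chi_2$, and $\phi$ is constant near $w$.

Since $\chi=1$ near $S$, the map $\phi$ is admissible. Since $\chi=1$ over a neighbourhood of $A$, it agrees with $\phi_1$ there. ∎

## 4. From correspondences to spectra

Let $\mathcal A_G$ be the simplicial category of cofibrant orthogonal $G$-spectra in the stable model structure [MM, Chapter III]. Its localization at the stable equivalences is $\mathrm{Sp}_G$.

For $V\in\mathbf L$, let $D_V=F_VS^V$ be the free spectrum on $S^V$ in level $V$. Maps $\Sigma^\infty_+X\wedge D_V\to E$ are then based $G$-maps $X_+\wedge S^V\to E(V)$. The functor $V\mapsto D_V$ from $\mathbf L^{\mathrm{op}}$ to cofibrant spectra is symmetric monoidal, and it sends all morphisms to stable equivalences [MM, III.4.5].

Define a 2-category $\mathbf P_G[n]$ with the objects of $\mathcal A_G$. A morphism from $A$ to $E$ is a pair
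$$\big(V\in\mathbf L,\ \ \Delta^n_+\wedge A\wedge D_V\to E\big),$$
and the 2-cells are the compatible isometric embeddings. Composition uses $D_{V\oplus W}\cong D_V\wedge D_W$ and the diagonal of $\Delta^n$. Taking nerves and diagonals gives a simplicial category $\mathcal P_G$ with
$$\mathcal P_G(A,E)=\operatorname*{hocolim}_{V\in\mathbf L}\ \mathrm{map}(A\wedge D_V,E).\tag{3}$$
Taking $V=0$ gives a functor $\mathcal A_G\to\mathcal P_G$.

**Lemma 4.1.** *The functor $\mathcal A_G\to\mathcal P_G$ becomes an equivalence after inverting the stable equivalences and their images. The resulting localization $\ell\colon\mathcal P_G\to\mathrm{Sp}_G$ is an equivalence on spaces of maps into fibrant spectra.*

*Proof.* If $E$ is fibrant, all transition maps in (3) are equivalences. Since $\mathbf L$ has an initial object, $\mathrm{map}(A,E)\to\mathcal P_G(A,E)$ is then an equivalence. So the fibrant objects span the same full subcategory of both ∞-categories. It is reflective in both, with fibrant replacement as the unit. In each case the reflection inverts all stable equivalences and its units are stable equivalences, so it is the localization in question. ∎

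Smooth $G$-manifolds are $G$-CW complexes by Illman's theorem, so their suspension spectra are cofibrant. A linear correspondence is in particular a map $\Sigma^\infty_+X\wedge D_V\to\Sigma^\infty_+Y$, and (2) is the composition law in $\mathbf P_G$. Restricting parameters from $\mathbb A^n$ to $\Delta^n$ therefore gives a functor $\mathcal B_G^{\mathrm{lin}}\to\mathcal P_G$. We define
$$\Phi\colon\ \mathcal B_G\xleftarrow{\ \simeq\ }\mathcal B_G^{\mathrm{lin}}\longrightarrow\mathcal P_G\xrightarrow{\ \ell\ }\mathrm{Sp}_G.\tag{4}$$

This functor extends $\Sigma^\infty_+$, since $\gamma$ factors through the linear correspondences with $V=0$.

Restriction along any homomorphism is left Quillen (see [BL, Part II]), and it commutes with all the constructions above. By the first assertion of Lemma 4.1, **the functor $\Phi$ is natural in $G\in\mathrm{Lie}^{\mathrm{op}}$**.

**Lemma 4.2.** *The functor $\mathcal B_G^{\mathrm{lin}}\to\mathcal P_G$ is fully faithful.*

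*Proof.* Both mapping spaces are homotopy colimits over $\mathbf L$, so we may fix $V$. Let $Q(M)$ be the set of all continuous based $G$-maps $\phi\colon(M\times X)_+\wedge S^V\to Y_+\wedge S^V$. Let $P(M)$ consist of those that are smooth on $U_\phi$. Restriction from $\mathbb A^\bullet$ to $\Delta^\bullet$ identifies $\|Q\|$ with the equivariant mapping space. It remains to apply Lemma 2.1(b) to $P\subset Q$.

Suppose that $\phi\in Q(M)$ lies in $P$ near a closed set $A$. Give $Y$ a complete Riemannian metric. Relative equivariant smooth approximation [Br, Theorem VI.4.2] deforms $\phi\colon U_\phi\to Y\times V$ to a smooth map. The homotopy can be chosen constant over a neighbourhood of $A$, and to move each point by less than $1$.

Extend this homotopy by the base point outside $U_\phi$. The closed subsets of $Y_+\wedge S^V$ that miss the base point are the subsets of $Y\times V$ that are proper over $Y$. This property is preserved by taking closed $1$-neighbourhoods. Hence the extension is continuous, and it gives the required concordance. ∎

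Choose $V_1\subset V_2\subset\cdots$ exhausting a complete $G$-universe. Let $\mathbf L^{\mathrm{top}}$ be the ∞-category obtained by giving the morphism sets of $\mathbf L$ their usual topology.

**Lemma 4.3.** *For every functor $K\colon\mathbf L^{\mathrm{top}}\to\mathcal S$, the map*
$$\operatorname*{hocolim}_nK(V_n)\to\operatorname*{hocolim}_{V\in\mathbf L}K(V)$$
*is an equivalence.*

*Proof.* Both sides preserve colimits in $K$, so we may take $K=\mathbf L^{\mathrm{top}}(U,-)$. The left side is then a finite product of infinite Stiefel manifolds, which is contractible.

On the right, the identity is homotopic to $(V,j)\mapsto(V\oplus U,(j,0))$. The rotation $(\cos t\cdot j,\ \sin t\cdot\mathrm{id}_U)$ is natural in $V$ and deforms this map to $(V,j)\mapsto(V\oplus U,(0,\mathrm{id}_U))$. The latter receives a natural transformation from the constant map at $(U,\mathrm{id}_U)$. So the right side is also contractible. ∎

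## 5. Proofs of Theorems A and B

We use some standard facts about $G$-spectra.

- Suspension spectra are connective, by the tom Dieck splitting.
- The fixed point functors $\mathrm{Sp}_G\to\mathrm{Sp}$ preserve colimits and are jointly conservative.
- The subcategory $\mathrm{Sp}_G^{\ge0}$ is the connective part of a right complete t-structure, so its stabilization is $\mathrm{Sp}_G$.

By the second fact and [HA, 1.4.3.9], the functor $\Omega^\infty\colon\mathrm{Sp}_G^{\ge0}\to\mathcal S_G$ is conservative and preserves sifted colimits.

**Proof of Theorem B.** Let $X$ be closed. By (3) and Lemma 4.3,
$$\mathcal P_G(\Sigma^\infty_+X,E)\simeq\operatorname*{hocolim}_n\ \mathrm{map}^G_*\big(X_+\wedge S^{V_n},E(V_n)\big).$$
This is a loop space whose homotopy groups are $\pi_k^G$ of the levelwise mapping spectrum $\mathrm{map}(X_+,E)$. Since $X$ is a finite $G$-CW complex, these groups are invariant under stable equivalences in $E$ [MM, III.3.9].

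Replacing $E$ fibrantly and applying Lemma 4.1, we see that $\ell$ is an equivalence on all spaces of maps out of $\Sigma^\infty_+X$. Together with Theorem 3.1 and Lemma 4.2, this proves the first assertion.

Thus $\Phi$ identifies $\mathcal B_G^{\mathrm{orb}}$ with the full subcategory of $\mathrm{Sp}_G^{\ge0}$ on the finite sums of the spectra $\Sigma^\infty_+G/H$. These objects corepresent a jointly conservative family of functors that preserve sifted colimits. The first equivalence follows from [HTT, 5.5.8.22], and the second follows by stabilization. ∎

**Proof of Theorem A.** We also write $\Phi$ for the composite $\mathrm{Corr}_G\to\mathcal B_G\to\mathrm{Sp}_G^{\ge0}$. It preserves finite coproducts, so it induces an adjunction
$$\mathbb K\colon\mathrm{Fun}^\times(\mathrm{Corr}_G^{\mathrm{op}},\mathcal S)\rightleftarrows\mathrm{Sp}_G^{\ge0}\colon\Phi^*,\qquad(\Phi^*E)(X)=\mathrm{Map}_G(X,\Omega^\infty E).$$
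By Lemma 2.2, each $\Phi^*E$ is a Mackey functor. The unit $F\to\Phi^*\mathbb KF$ therefore gives a map
$$|F(\mathbb A^\bullet\times G/H)|\longrightarrow(\Omega^\infty\mathbb KF)^H.\tag{5}$$

For representable $F$, this is an equivalence by Theorem B. Both sides preserve sifted colimits in $F$, and the representables generate the product-preserving presheaves under sifted colimits [HTT, §5.5.8]. So (5) is always an equivalence. This proves part 3.

Now let $F$ be a Mackey functor. It preserves products by descent, and the left side of (5) is $F(G/H)$ by homotopy invariance. The unit is thus a map of homotopy invariant sheaves that is an equivalence on orbits. By Lemma 2.2 it is an equivalence. Since $\Phi^*$ is conservative, we obtain
$$\mathrm{Sp}_G^{\ge0}\simeq\mathrm{Mack}_G(\mathcal S).$$

This equivalence lies over the presheaves on $\mathrm{Mfd}_G$, in which $\mathcal S_G$ is fully embedded by Lemma 2.2. Taking fibres over $\mathrm{Map}_G(-,A)$ proves part 2.

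The conditions defining Mackey functors are limit conditions. For every presentable $\mathcal D$ we therefore have
$$\mathrm{Mack}_G(\mathcal D)\simeq\mathrm{Mack}_G(\mathcal S)\otimes\mathcal D\simeq\mathrm{Sp}_G^{\ge0}\otimes\mathcal D.$$
Taking $\mathcal D=\mathrm{Sp}$ gives the stable equivalence in part 1.

It remains to compare the products. Give $\mathbf{Corr}_G[T]$ the tensor product $X\times X'$ on objects and $Z\times_TZ'$ on correspondences. Give $\mathbf{Lin}_G[T]$ and $\mathbf P_G[n]$ the tensor product
$$(V,\phi)\otimes(V',\phi')=(V\oplus V',\phi\wedge\phi').$$
These are symmetric monoidal bicategories, and the 2-functors between them are symmetric monoidal. All the constraints are the canonical isomorphisms that regroup and permute factors and summands. Their coherence follows from that of fibre products, direct sums and the symmetric monoidal functor $V\mapsto D_V$.

Classifying spaces and geometric realization preserve finite products. Smashing with a cofibrant spectrum preserves stable equivalences between cofibrant spectra, so $\ell$ is a symmetric monoidal localization. Hence (4) is symmetric monoidal. Its colimit-preserving extension to presheaves is then symmetric monoidal for Day convolution. By the equivalences just proved, this extension is the localization onto Mackey functors. ∎

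**Remark 5.1.** The deloopings are explicit. For $F$ as in part 3, the category of representables over $F$ is sifted. So for every $G$-manifold $N$,
$$\big(\Omega^\infty(N_+\wedge\mathbb KF)\big)^H\simeq\operatorname*{colim}_{Y\to F}\ \mathcal B_G(G/H,N\times Y).$$
The $V$-th space of $\mathbb KF$ is the fibre of the map from the case $N=S^V$ to the case $N=*$.

## 6. Global spectra

Let $\mathrm{Glo}$ be the global orbit ∞-category, with objects $\mathbf BG$. For $I\in\{\mathrm{Lie},\mathrm{Glo}\}$ and a functor $\mathcal X\colon I^{\mathrm{op}}\to\mathrm{Pr}^{\mathrm L}$, let $\Gamma_I(\mathcal X)$ be the ∞-category of those sections of the associated cocartesian fibration that are cocartesian over injective homomorphisms. An object is a coherent family of objects $E_G\in\mathcal X(G)$ and maps $\alpha^*E_K\to E_G$, for $\alpha\colon G\to K$, which are invertible when $\alpha$ is injective. Colimits in $\Gamma_I(\mathcal X)$ are computed pointwise.

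We use the following known results.

- **(G1)** The functor $\mathbf B\colon\mathrm{Lie}\to\mathrm{Glo}$ preserves finite products, and it is surjective on objects and on homotopy classes of morphisms. Surjective and injective homomorphisms form a factorization system on $\mathrm{Glo}$ [LNP, §6; BL, Part I].
- **(G2)** The diagram $G\mapsto\mathcal S_G$, with its point-set restriction functors, extends to $\mathrm{Glo}^{\mathrm{op}}$. Naturally in $\mathbf BG$, the category $\mathcal S_G$ consists of the presheaves on $\mathrm{Glo}_{/\mathbf BG}$ that are left Kan extended from the injective maps to $\mathbf BG$ [BL, Theorem B and its proof]. By (G1), these are the presheaves that invert surjections.
- **(G3)** The diagram $G\mapsto\mathrm{Sp}_G$ and the transformation $\Sigma^\infty_+$ also extend to $\mathrm{Glo}^{\mathrm{op}}$, by inverting representation spheres pointwise [BL, Theorem C and its proof]. Passing to underlying $G$-spectra identifies global spectra with $\Gamma_{\mathrm{Glo}}(\mathrm{Sp}_\bullet)$ [LNP, main theorem]; see also [GLP, Part 1].

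The functor $\Phi$ was constructed naturally over $\mathrm{Lie}$ only. The next proposition shows that this suffices, because the higher morphisms of $\mathrm{Glo}$ impose no further structure.

**Proposition 6.1.** *Restriction $\Gamma_{\mathrm{Glo}}(\mathcal X)\to\Gamma_{\mathrm{Lie}}(\mathcal X)$ is an equivalence for $\mathcal X=\mathcal S_\bullet$, $\mathrm{Sp}_\bullet$ and $\mathrm{Sp}_\bullet^{\ge0}$.*

*Proof.* **Spaces.** Let $I$ be either index category. Let $\mathcal O_I$ be the full subcategory of the comma category $\mathrm{Glo}\downarrow I$ on the pairs $(G,\ x\colon\mathbf BH\to\mathbf BG)$ with $x$ injective. For $y\colon\mathbf BJ\to\mathbf BK$, its mapping spaces are
$$\mathcal O_I\big((K,y),(G,x)\big)=I(K,G)\times_{\mathrm{Glo}(\mathbf BJ,\mathbf BG)}\mathrm{Glo}(\mathbf BJ,\mathbf BH).\tag{6}$$
Let $\pi\colon\mathcal O_I\to\mathrm{Glo}$ send $(G,x)$ to $\mathbf BH$. Let $W$ be the class of maps that $\pi$ inverts, and put $\delta L=(L,\mathrm{id}_{\mathbf BL})$.

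Sections of $G\mapsto\mathrm{PSh}(\mathrm{Glo}_{/\mathbf BG})$ are presheaves on the comma category [GHN, §7]. Image factorization makes $\mathcal O_I$ reflective in that category. By (G2), sections of $\mathcal S_\bullet$ are therefore presheaves on $\mathcal O_I$. Such a presheaf lies in $\Gamma_I(\mathcal S_\bullet)$ exactly when it inverts the maps
$$(G,x)\to(K,\alpha x),\qquad\alpha\colon G\to K\text{ injective}.\tag{7}$$

Every object receives a map (7) from some $\delta H$. Moreover, every map in $W$ with source $\delta H$ is of the form (7), up to equivalence. By two-out-of-three, $\Gamma_I(\mathcal S_\bullet)$ consists of the presheaves that invert $W$.

We claim that $\pi^*\colon\mathrm{PSh}(\mathrm{Glo})\to\Gamma_I(\mathcal S_\bullet)$ is an equivalence. Identify objects with representable presheaves, and consider the unit $\delta L\to\pi^*\mathbf BL$ of $\pi_!\dashv\pi^*$. A map $(G,x)\to\pi^*\mathbf BL$ is a morphism $\varphi\colon\mathbf BH\to\mathbf BL$. By (6) and (G1), the pullback of the unit along this map has, at $(K,y)$, the value
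$$I(K,G\times L)\times_{\mathrm{Glo}(\mathbf BJ,\mathbf B(G\times L))}\mathrm{Glo}(\mathbf BJ,\mathbf BH).$$
The pullback is therefore represented by $(G\times L,(x,\varphi))$, and its projection to $(G,x)$ lies in $W$. By universality of colimits, the unit at $\delta L$ is a colimit of maps in $W$. In particular it is a $W$-local equivalence.

The functor $\pi_!$ inverts $W$, so the unit is a $W$-local equivalence at every representable. Since $\pi^*\pi_!$ preserves colimits, the same holds at every presheaf. At a $W$-local presheaf the unit is thus an equivalence. As $\pi^*$ is conservative, the claim follows. It holds compatibly for both choices of $I$, which proves the case of spaces.

**Spectra.** The fibrewise adjunctions $\Sigma^\infty_+\dashv\Omega^\infty$ form a relative adjunction [HA, §7.3.2], so they induce an adjunction on sections. Both functors commute with restriction to subgroups, so this restricts to an adjunction between $\Gamma_I(\mathcal S_\bullet)$ and $\Gamma_I(\mathrm{Sp}_\bullet)$.

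Put $P_L=\Sigma^\infty_+\pi^*\mathbf BL$. Evaluation at the identity of $\mathbf BL$ gives
$$\mathrm{Map}(P_L,E)\simeq\Omega^\infty(E_L)^L.$$
Since $(E_G)^L\simeq(E_L)^L$ for $L\le G$, the objects $P_L$ generate $\Gamma_I(\mathrm{Sp}_\bullet)$ under colimits and shifts.

Restriction from $\mathrm{Glo}$ to $\mathrm{Lie}$ preserves colimits and sends $P_L$ to $P_L$. By the displayed formula, it is an equivalence on maps out of $P_L$. It is therefore fully faithful and essentially surjective. Passing to the full subcategories of pointwise connective objects gives the last case. ∎

**Proof of Theorem C.** Presheaves on $\mathrm{Corr}_{\mathrm{gl}}$ are sections of the presentable fibration over $\mathrm{Lie}^{\mathrm{op}}$ with fibres $\mathrm{PSh}(\mathrm{Corr}_G)$ [GHN, §7].

Since $\Phi$ is natural in $G$, so are the localizations $\mathrm{PSh}(\mathrm{Corr}_G)\to\mathrm{Sp}_G^{\ge0}$. By Theorem A, their right adjoints identify the fibration of the categories $\mathrm{Sp}_G^{\ge0}$ with the full subfibration of Mackey functors. Presheaves $F$ for which every $F(G,-)$ is a Mackey functor therefore correspond to sections $(E_G,\ \alpha^*E_K\to E_G)$.

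Under this correspondence, $F(G,G/H)\to F(H,*)$ is obtained by applying $\Omega^\infty(-)^H$ to $\mathrm{res}^G_HE_G\to E_H$. Applying two-out-of-three to chains $L\le H\le G$, we see that all these maps are equivalences if and only if all the maps $\mathrm{res}^G_HE_G\to E_H$ are.

Global Mackey functors in spaces thus form $\Gamma_{\mathrm{Lie}}(\mathrm{Sp}_\bullet^{\ge0})$. The same argument with presheaves of spectra gives $\Gamma_{\mathrm{Lie}}(\mathrm{Sp}_\bullet)$. Proposition 6.1 and (G3) complete the proof. ∎

## 7. The Gepner–Nikolaus stabilization vanishes

By [BL, Theorem A], global spaces and $G$-global spaces are
$$\mathcal S_{\mathrm{gl}}=\mathrm{PSh}(\mathrm{Glo}),\qquad\mathcal S_{G\text{-gl}}=\mathrm{PSh}(\mathrm{Glo}_{/\mathbf BG}),$$
and the second is an algebra over the first by pullback. An $\mathcal S_{\mathrm{gl}}$-module $\mathcal M$ in $\mathrm{Pr}^{\mathrm L}$ is *stable in the sense of Gepner and Nikolaus* if it is pointed and, for every $G$, all $G$-representation spheres act invertibly on
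$$\mathcal M_G=\mathcal S_{G\text{-gl}}\otimes_{\mathcal S_{\mathrm{gl}}}\mathcal M\simeq\mathcal S_{G\text{-gl},*}\otimes_{\mathcal S_{\mathrm{gl}}}\mathcal M.$$

**Proof of Theorem D.** Let $\mathcal M$ be such a module. Taking $G=1$ shows that $\mathcal M$ is stable in the usual sense. Now let $G$ be a nontrivial finite group. Since $\mathrm{Sp}_G$ is obtained from pointed $G$-spaces by inverting the representation spheres [GM, Appendix C], the category $\mathcal M_G$ is an $\mathrm{Sp}_G$-module [Ro, Proposition 2.9].

The module structure on $\mathcal S_{G\text{-gl}}$ comes from the action of $\mathrm{Glo}$ on $\mathrm{Glo}_{/\mathbf BG}$ in which $\mathbf BK$ sends $\alpha\colon H\to G$ to $K\times H\to H\to G$. The forgetful functor to $\mathrm{Glo}$ is linear for this action.

Define $\epsilon\colon\mathrm{Glo}_{/\mathbf BG}\to[1]=\{0<1\}$ by setting $\epsilon(\alpha)=1$ exactly when $\alpha$ is surjective. This is a functor, and the action does not change its values. Because its target is a poset, it is $\mathrm{Glo}$-linear for the trivial action on $[1]$.

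We therefore have a $\mathrm{Glo}$-linear functor $\mathrm{Glo}_{/\mathbf BG}\to[1]\times\mathrm{Glo}$. Passing to presheaves and tensoring with $\mathcal M$ gives an exact functor
$$\Psi\colon\mathcal M_G\to\mathrm{Fun}([1]^{\mathrm{op}},\mathcal M).$$

Fix $m\in\mathcal M$ and put $n=\mathrm{id}_{\mathbf BG}\otimes m\in\mathcal M_G$. Then $G_+\wedge n=(\mathbf B1\to\mathbf BG)\otimes m$. Writing a presheaf $F$ on $[1]$ as $F(1)\to F(0)$, we have
$$\Psi(n)=(\mathbf BG\otimes m\xrightarrow{\ \mathrm{id}\ }\mathbf BG\otimes m),\qquad\Psi(G_+\wedge n)=(0\to m).$$
Every map from the first object to the second is null. In particular, $\Psi$ annihilates the transfer $n\to G_+\wedge n$.

In $\mathrm{Sp}_G$, the composite $\Sigma^\infty_+G\to\mathbb S\to\Sigma^\infty_+G$ of the projection and the transfer is the sum of the $|G|$ translations. The functor $\Psi$ sends each translation of $G_+\wedge n$ to the identity, because the object $(0,\mathbf B1)$ has a contractible space of endomorphisms. Hence $|G|\cdot\mathrm{id}_m=0$.

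Taking $G$ of order $2$ and of order $3$ gives $\mathrm{id}_m=0$. So $\mathcal M=0$. ∎

By the remark of Brink and Lenz cited in §1.3, it follows that their global ∞-category of global spectra does not come from an $\mathcal S_{\mathrm{gl}}$-module, as they suspected.
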